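\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\tors}{\operatorname{tors}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Homology growth depends on the chain]{Homology growth in positive characteristic depends on the chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20J06, 20E26; Secondary 20F65, 37A20, 14G17}
\keywords{L\"uck approximation, rank gradient, torsion growth, free-by-cyclic groups}

\begin{abstract}
We show that L\"uck approximation fails in every positive characteristic, already for free groups. We then construct a free-by-cyclic group and a hyperbolic group, both with vanishing first $\ell^2$-Betti number, that have a residual chain along which the rank, the first mod $p$ Betti number and the logarithm of the torsion in first homology grow linearly in the index. Along another chain the rank grows sublinearly. The proof counts functions of low degree on Lang covers of an affine space.
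\end{abstract}
\maketitle

\section{Introduction}

This paper has two aims: to disprove the analogue of L\"uck's approximation theorem in positive characteristic, and to deduce that neither the rank gradient nor the first $\bbF_p$-homology gradient is an invariant of a group.

A \emph{residual chain} in a group $G$ is a decreasing sequence $(G_i)$ of normal subgroups of finite index with trivial intersection. It is a \emph{residual $p$-chain} if all indices are powers of the prime $p$. If $G$ is infinite and finitely presented, and $d$ denotes the minimal number of generators, then
\begin{equation}\label{eq:basic}
b_1^{(2)}(G)=\lim_{i}\frac{b_1(G_i;\bbQ)}{[G:G_i]}\le\liminf_{i}\frac{b_1(G_i;\bbF_p)}{[G:G_i]}\le\lim_{i}\frac{d(G_i)}{[G:G_i]}.
\end{equation}
The equality is L\"uck's theorem~\cite{Lu94}, and the last limit is Lackenaby's \emph{rank gradient}~\cite{La05}. Two basic questions are whether all terms are equal and whether the last two depend on the chain; see \cite{AN,Lu16,JZ}. These questions underlie the discussion of torsion growth by Bader and Sauer \cite[\S3.2.3]{BS}. Property~T forces the first term to vanish, and they ask whether it does the same for the last two.

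Our main result shows that the vanishing of the first term does not imply that of the others, even for groups that fibre.

\begin{theorem}\label{thm:fbc}
For every prime $p$ there is a semidirect product $G$ of a finitely generated free group by $\bbZ$ with two residual $p$-chains $(G_i)$ and $(G_i')$ such that
\[
\liminf_i\frac{b_1(G_i;\bbF_p)}{[G:G_i]}>0,\qquad
\liminf_i\frac{\log\#\tors H_1(G_i;\bbZ)}{[G:G_i]}>0,\qquad
\lim_i\frac{d(G_i')}{[G:G_i']}=0.
\]
\end{theorem}

The same happens in negative curvature.

\begin{theorem}\label{thm:hyp}
For every prime $p$ there is a torsion-free hyperbolic group $G$ with $b_1^{(2)}(G)=0$ and two residual chains that satisfy the three assertions of Theorem~\ref{thm:fbc}.
\end{theorem}

Ab\'ert and Nikolov \cite{AN} proved that the cost of $G\curvearrowright\varprojlim G/G_i$ is the rank gradient plus one. In view of \eqref{eq:basic} we obtain the following.

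\begin{cor}\label{cor:cost}
For the groups of Theorems~\ref{thm:fbc} and~\ref{thm:hyp}, the rank gradient and the first $\bbF_p$-homology gradient depend on the chain. These groups have a free profinite action of cost $1$ and another one of cost greater than $1=1+b_1^{(2)}(G)$.
\end{cor}

Behind these results is the failure of the following conjecture, which is surveyed in \cite{JZ,Lu16}. For an $n\times n$ matrix $A$ over $\bbF_pG$ and a normal subgroup $G'$ of finite index, let $\operatorname{null}(A,G')$ be the dimension of the kernel of $A$ on $\bbF_p[G/G']^n$, divided by $[G:G']$.

\begin{conjecture}[L\"uck approximation over $\bbF_p$]\label{conj:luck}
Along a residual chain $(G_i)$, the sequence $\operatorname{null}(A,G_i)$ converges to a limit that does not depend on the chain.
\end{conjecture}

For $p$-chains the limit does exist; see \cite{BLLS}.

\begin{theorem}\label{thm:free}
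For every prime $p$ there are a finitely generated free group $F$, a square matrix $A$ whose entries are elements of $F$, and two residual $p$-chains $(F_i)$ and $(F_i')$ such that
\[
\inf_i\operatorname{null}(A,F_i)>0\quad\text{and}\quad\lim_i\operatorname{null}(A,F_i')=0.
\]
In particular, Conjecture~\ref{conj:luck} is false.
\end{theorem}

All of this is deduced from one statement about finite $p$-groups.

\begin{theorem}\label{thm:code}
Let $\ell\ge 11$ be a power of $p$ and let $q=\ell^2$. Let $H$ be the free product of $q$ elementary abelian groups of order $q$. Then $H$ has a residual $p$-chain $(H_i)$ for which the functions $H/H_i\to\bbF_p$ that sum to zero over every left coset of every free factor form a space of dimension at least $[H:H_i]/(24q^4)$.
\end{theorem}

This linear system has as many equations as unknowns, and over $\bbQ$ the equations are asymptotically independent. In characteristic $p$ we realize the cosets as the rational points of lines in an \'etale cover of affine $4$-space. A function of degree at most $q-2$ sums to zero over each line. The point is that such functions are abundant, uniformly in the cover.

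\begin{remark}[Earlier work]
The closest earlier result is due to Avramidi, Okun and Schreve \cite{AOS}. They found right-angled Artin groups whose $\bbF_p$-homology grows faster than their rational homology, and whose torsion grows exponentially. This occurs in degrees at least two and comes from torsion in the homology of the defining flag complex. Their homology gradients do not depend on the chain.

In degree one, arbitrarily fast torsion growth is known for finitely generated solvable groups \cite{KKN}. To our knowledge, Theorem~\ref{thm:fbc} gives the first finitely presented group with exponential torsion growth in first homology along a residual chain. For vanishing results see \cite{ABFG,FMW,Sl} for higher rank lattices and \cite{AHK} for polynomially growing free-by-cyclic groups.

Corollary~\ref{cor:cost} also shows that our groups do not have fixed price in the sense of Gaboriau \cite{Ga}. We understand that a group without fixed price, an amalgam of the form $A*_J(J\times\bbZ)$, was recently announced by OpenAI. We have not been able to consult that work, and we claim no priority for the failure of fixed price as such.
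\end{remark}

\begin{remark}[Origin of the method]
The spaces in Theorem~\ref{thm:code} are Tanner codes \cite{Ta}. Codes of functions that have low degree along cosets of unipotent subgroups were studied by Dinur, Liu and Zhang \cite{DLZ}, who obtain positive rate by counting constraints when the local rate is high. Our construction was suggested by the restriction of Hilbert modular forms to the supersingular locus, which at an inert prime is a configuration of projective lines \cite{BG}. The proof uses none of that theory. It combines Lang's covers \cite{Lang} with the familiar fact that Cartier operators contract degrees; compare \cite{An}.
\end{remark}

In \S\ref{sec:low} we count functions of low degree on \'etale covers of affine space. In \S\ref{sec:tower} we construct the covers and prove Theorem~\ref{thm:code}. In \S\ref{sec:groups} we pass to first homology and prove Theorems~\ref{thm:fbc}, \ref{thm:free} and~\ref{thm:hyp}. Our groups do not have property~T, so the question of Bader and Sauer itself is not settled here. We return to it in \S\ref{subsec:T}.

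\section{Functions of low degree on \'etale covers}\label{sec:low}

In this section $k$ is a field of characteristic $p$ with $q$ elements and $S=k[z_1,\dots,z_n]$. Further, $R$ is an \'etale $S$-algebra that is free of finite rank $N\ge1$. In particular, $R$ is reduced.

\subsection{The degree}
For $f\in R$ write the characteristic polynomial of multiplication by $f$ as $T^N+\sum_{j\ge1}(-1)^je_j(f)T^{N-j}$ with $e_j(f)\in S$. Define
\[
\deg f=\max_{j}\frac{\deg e_j(f)}{j},\qquad R_{\le\delta}=\{f\in R:\deg f\le\delta\}.
\]
On the right of the first formula, $\deg$ is the total degree on $S$.

We use the following fact about Newton polygons. Let $-D$ be a real valuation on a domain. Then every root $y$ of $T^N+c_1T^{N-1}+\dots+c_N$ satisfies
\begin{equation}\label{eq:newton}
D(y)\le\max_j D(c_j)/j,
\end{equation}
and equality holds for some root if the polynomial splits.

Let $\Omega$ be an algebraic closure of $k(z_1,\dots,z_n)$, and extend the valuation $-\deg$ to $\Omega$. By \eqref{eq:newton} we have $\deg f=\max_\sigma\deg\sigma(f)$, where $\sigma$ runs through the $N$ homomorphisms of $S$-algebras $R\to\Omega$. Hence the degree on $R$ extends the one on $S$, the sets $R_{\le\delta}$ are $k$-subspaces, and
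\[
\deg(fg)\le\deg f+\deg g,\qquad\deg f^m=m\deg f.
\]

\subsection{Moderate covers}
Since $R$ is \'etale over $S$, there is a unique homomorphism of $k$-algebras $\tau\colon R\to R[[\xi_1,\dots,\xi_n]]$ that sends $z_i$ to $z_i+\xi_i$ and is the identity modulo the $\xi_i$. We write
\[
\tau(f)=\sum_\alpha(\partial^\alpha f)\,\xi^\alpha.
\]
Thus the $\partial^\alpha$ are the Hasse derivatives.

\begin{defn}
Let $\kappa\ge0$. We call $R$ \emph{$\kappa$-moderate} if it is generated over $S$ by elements $f$ for which $\deg\partial^\alpha f-\kappa|\alpha|$ is bounded above as a function of $\alpha$.
\end{defn}

The unspecified bound improves to a sharp one, valid for all elements.

\begin{lemma}\label{lem:cauchy}
If $R$ is $\kappa$-moderate, then $\deg\partial^\alpha f\le\deg f+\kappa|\alpha|$ for every $f\in R$ and every $\alpha$.
\end{lemma}

\begin{proof}
Fix $\sigma\colon R\to\Omega$ and $\kappa'>\kappa$. Let $\mathcal B\subset\Omega[[\xi]]$ be the ring of series $\sum c_\alpha\xi^\alpha$ for which $\deg c_\alpha-\kappa'|\alpha|\to-\infty$. Put
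\[
D\Bigl(\sum c_\alpha\xi^\alpha\Bigr)=\max_\alpha\bigl(\deg c_\alpha-\kappa'|\alpha|\bigr).
\]
By Gauss's lemma, $-D$ is a valuation on $\mathcal B$. The homomorphism $\sigma\tau$ maps $S$ and the given generators into $\mathcal B$, so it maps $R$ into $\mathcal B$.

For $e\in S$ we have $D(e(z+\xi))\le\deg e$. Apply $\sigma\tau$ to the Cayley--Hamilton identity for $f$. Then \eqref{eq:newton} gives $D(\sigma\tau f)\le\deg f$. Now let $\kappa'$ tend to $\kappa$ and take the maximum over $\sigma$.
\end{proof}

\subsection{Counting functions}
The constants in the next lemma depend on $n$ and $\kappa$ only, and not on the cover.

\begin{lemma}\label{lem:count}
Let $R$ be $\kappa$-moderate and let $\delta=n(\kappa+1)+1$. Then $\dim_kR_{\le\delta}\ge N/n!$.
\end{lemma}

\begin{proof}
Let $P$ be a power of $p$. The monomials $z^\beta$ with $\beta\in\{0,\dots,P-1\}^n$ form a basis of $S$ over its subring of $P$-th powers. The relative Frobenius of an \'etale algebra is an isomorphism, so the same holds for $R$. Thus every $f\in R$ has a unique expression
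\[
f=\sum_\beta z^\beta f_\beta^{P},
\]
and the map $f\mapsto(f_\beta)_\beta$ is additive and injective.

Let $\omega=(P-1,\dots,P-1)$. We have $\tau(g^P)\equiv g^P$ modulo $(\xi_1^P,\dots,\xi_n^P)$, so $\partial^\omega$ is linear over $P$-th powers. For $0\le m\le 2P-2$, Lucas's theorem shows that $\binom m{P-1}$ vanishes modulo $p$ unless $m=P-1$. It follows that
\[
f_\beta^P=\partial^\omega\bigl(z^{\omega-\beta}f\bigr).
\]
If $\deg f\le P$, then Lemma~\ref{lem:cauchy} yields
\[
P\deg f_\beta\le P+n(P-1)+\kappa n(P-1)\le P\delta.
\]
Comparing dimensions over $\bbF_p$ gives
\begin{equation}\label{eq:upper}
\dim_k R_{\le P}\le P^n\dim_kR_{\le\delta}.
\end{equation}

Now choose an $S$-basis of $R$, and let the integer $C$ bound the degrees of its members. Multiplying the basis by polynomials of degree at most $P-C$ shows that
\[
\dim_kR_{\le P}\ge N\binom{P-C+n}{n}\qquad(P\ge C).
\]
Insert this into \eqref{eq:upper}, divide by $P^n$ and let $P\to\infty$.
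\end{proof}

Let $\mathcal X=\operatorname{Spec}R$. A \emph{line} in $\mathcal X$ is a $k$-morphism $\rho\colon\mathbb A^1\to\mathcal X$ whose composite with the projection to $\mathbb A^n$ is affine linear.

\begin{prop}\label{prop:code}
Let $R$ be $\kappa$-moderate with $n(\kappa+1)+1\le q-2$. Assume that every point of $k^n$ has $N$ preimages in $\mathcal X(k)$. Then the functions $\phi\colon\mathcal X(k)\to k$ that satisfy
\[
\sum_{x\in k}\phi(\rho(x))=0\quad\text{for every line }\rho
\]
form a space of dimension at least $N/n!$.
\end{prop}

\begin{proof}
Let $f\in R_{\le q-2}$ and let $\rho$ be a line. The polynomial $\rho^*f\in k[x]$ is a root of a monic polynomial whose coefficients $\pm\rho^*e_j(f)$ have degree at most $j(q-2)$. By \eqref{eq:newton} it has degree at most $q-2$. Hence its values on $k$ sum to zero.

By Lemma~\ref{lem:count} it remains to show that $f=0$ if $f$ vanishes on $\mathcal X(k)$. Over the completed local ring at a point of $k^n$, the algebra $R$ splits into $N$ copies of that ring. All $N$ components of $f$ lie in the maximal ideal. So $e_j(f)$, their $j$-th elementary symmetric function, vanishes to order at least $j$ at every point of $k^n$.

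The multiplicities of a non-zero polynomial of degree $m$ at the points of $k^n$ add up to at most $mq^{n-1}$; see \cite{DKSS}. Since $\deg e_j(f)<jq$, we conclude that $e_j(f)=0$ for all $j\ge1$. Thus $f$ is nilpotent, and so $f=0$.
\end{proof}

\section{A tower of finite $p$-groups}\label{sec:tower}

From now on $\ell\ge11$ is a power of $p$, $q=\ell^2$ and $k=\bbF_q$. For a matrix $Y$ over a commutative $k$-algebra, $Y^{(\ell)}$ and $Y^{(q)}$ denote entrywise powers. For scalars and matrices over $k$ we write $\bar Y=Y^{(\ell)}$, so that $\bar{\bar Y}=Y$.

For $\lambda\in k$ let $U_\lambda$ be a copy of the additive group of $k$, and let
\[
H=\mathop{\ast}_{\lambda\in k}U_\lambda.
\]
Let $F$ be the kernel of the homomorphism $H\to k$ that is the identity on each $U_\lambda$. It is a finitely generated free group of index $q$ in $H$.

\subsection{The finite quotients}
Fix $i\ge1$. For a commutative $k$-algebra $\Lambda$, adjoin to $M_2(\Lambda)$ two variables $s,t$ that commute with all matrices but not with each other. Impose $s^2=t^2=0$, and set all words of length greater than $i$ equal to zero. The elements of the resulting ring are the sums $\sum_wg_ww$, where $g_w\in M_2(\Lambda)$ and $w$ runs through the alternating words in $s,t$ of length at most $i$. Those with constant term $1$ form a group $\mathcal G_i(\Lambda)$.

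Let $w^*$ be obtained from $w$ by interchanging $s$ and $t$. The formula
\[
\Phi\Bigl(\sum_wg_ww\Bigr)=\sum_wg_w^{(\ell)}w^*
\]
defines a ring endomorphism, natural in $\Lambda$. Put
\[
Q_i=\{g\in\mathcal G_i(k):\Phi(g)=g\},\qquad\mathcal Q_i=M_2(k)\times Q_i,
\]
where $M_2(k)$ is regarded as an additive group. In an element of $Q_i$ the coefficients of the $i$ words beginning with $s$ can be chosen freely, and they determine the others. So $\#Q_i=q^{4i}$, and $\mathcal Q_i$ is a $p$-group.

For $\lambda\in k$ consider the rank one matrix
\[
X_\lambda=v_\lambda w_\lambda,\qquad v_\lambda=\begin{pmatrix}1\\ \lambda\end{pmatrix},\qquad w_\lambda=\begin{pmatrix}-\bar\lambda&1\end{pmatrix}.
\]
We have
\begin{equation}\label{eq:pairing}
w_\lambda\bar v_\mu=\bar\mu-\bar\lambda,\qquad\bar w_\lambda v_\mu=\mu-\lambda.
\end{equation}
In particular, $X_\lambda\bar X_\lambda=\bar X_\lambda X_\lambda=0$. Therefore
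\[
u_\lambda(x)=1+xX_\lambda s+x^\ell\bar X_\lambda t
\]
defines a homomorphism from the additive group of $\Lambda$ to $\mathcal G_i(\Lambda)$, and
\begin{equation}\label{eq:line}
\Phi(u_\lambda(x))=1+x^\ell\bar X_\lambda t+x^qX_\lambda s=u_\lambda(x)\bigl(1+(x^q-x)X_\lambda s\bigr).
\end{equation}
So $u_\lambda(x)\in Q_i$ for $x\in k$. Define
\[
\pi_i\colon H\to\mathcal Q_i,\qquad U_\lambda\ni x\mapsto(xX_\lambda,u_\lambda(x)),
\]
and let $H_i=\ker\pi_i$.

\begin{lemma}\label{lem:chain}
The groups $H_i$ form a residual $p$-chain in $H$, and they are contained in $F$.
\end{lemma}

\begin{proof}
They decrease, since $\pi_i$ is a truncation of $\pi_{i+1}$. They lie in $F$, since the upper right entry of each $X_\lambda$ is $1$.

Consider a reduced word $x_1\cdots x_m$ with $0\ne x_r\in U_{\lambda_r}$ and $\lambda_r\neq\lambda_{r+1}$, and let $i\ge m$. In $u_{\lambda_1}(x_1)\cdots u_{\lambda_m}(x_m)$, the coefficient of the word $sts\cdots$ of length $m$ is
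\[
x_1X_{\lambda_1}\cdot\bar x_2\bar X_{\lambda_2}\cdot x_3X_{\lambda_3}\cdots.
\]
This is non-zero by \eqref{eq:pairing}. Hence the intersection of the $H_i$ is trivial.
\end{proof}

\subsection{The Lang covers}
Let $S$ be the polynomial ring over $k$ in the four entries of a $2\times2$ matrix $Z$. Put
\[
E(Z)=1+(Z^{(q)}-Z)s.
\]
Since $s^2=0$, we have $E(Z+Z')=E(Z)E(Z')$. Let $R_i$ be the $S$-algebra generated by the $8i$ entries of the matrices $g_w$ of a general element $g\in\mathcal G_i$, subject to
\begin{equation}\label{eq:lang}
\Phi(g)=g\,E(Z).
\end{equation}

\begin{lemma}\label{lem:etale}
The $S$-algebra $R_i$ is \'etale and free of rank $N=\#Q_i$. The set of $k$-points of $\operatorname{Spec}R_i$ is $\mathcal Q_i$, with $N$ points over each point of $M_2(k)$.
\end{lemma}

\begin{proof}
With $g_\emptyset=1$, the coefficient of a non-empty word $w$ in \eqref{eq:lang} reads
\[
g_{w^*}^{(\ell)}=\begin{cases}g_w+g_{w'}(Z^{(q)}-Z)&\text{if }w=w's,\\ g_w&\text{if $w$ ends in $t$.}\end{cases}
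\]
These equations express the $\ell$-th power of each unknown as a polynomial of degree at most one in the unknowns. So the monomials with all exponents less than $\ell$ form an $S$-basis, and the rank is $\ell^{8i}=\#Q_i$.

The left sides have derivative zero. The Jacobian matrix of the right sides is unitriangular when the words are ordered by length. Hence $R_i$ is \'etale. Finally, $E(Z)=1$ for $Z\in M_2(k)$, which gives the last claim.
\end{proof}

The next lemma says that the ramification at infinity is of size about $\sqrt q$, however large $i$ is.

\begin{lemma}\label{lem:moderate}
The algebra $R_i$ is $\kappa$-moderate for $\kappa=2q/(\ell-1)$.
\end{lemma}

\begin{proof}
Arrange the four variables $\xi$ as a matrix, and write $\tau(g)=gh$. Then $h\in\mathcal G_i(R_i[[\xi]])$ and $h\equiv1$ modulo $\xi$. Applying $\tau$ to \eqref{eq:lang} gives $E(Z)\Phi(h)=h\,E(Z+\xi)$. Thus $y=h-1$ satisfies
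\begin{equation}\label{eq:fix}
y=E(Z)\,\Phi(y)\,E(Z+\xi)^{-1}-(\xi^{(q)}-\xi)s.
\end{equation}
The map $\Phi$ multiplies the $\xi$-adic order by $\ell$. So $y$ is the $\xi$-adic limit of the sequence obtained by iterating the right side of \eqref{eq:fix}, starting from $0$. In particular, its entries lie in $S[[\xi]]$.

Give the entries of $Z$ weight $1$ and the entries of $\xi$ weight $-\kappa$. All monomials in $E(Z)$ and $E(Z+\xi)^{-1}$ have weight at most $q$. All monomials in the last term of \eqref{eq:fix} have weight at most $-\kappa$. The map $\Phi$ multiplies weights by $\ell$, and
\[
2q-\ell\kappa=-\kappa.
\]
By induction, all monomials in all iterates have weight at most $-\kappa$. The same then holds for $y$.

Consequently, the coefficient $h_\alpha$ of $\xi^\alpha$ in $h$ has entries of degree at most $\kappa|\alpha|$. Since $\partial^\alpha g=g\,h_\alpha$, the entries of $g$ are generators as required.
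\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
We apply Proposition~\ref{prop:code} to $R_i$ with $n=4$. Since $\ell\ge11$,
\[
4(\kappa+1)+1=\frac{8q}{\ell-1}+5\le\frac{4q}5+5\le q-2.
\]
The other hypotheses hold by Lemmas~\ref{lem:etale} and~\ref{lem:moderate}.

Let $(Z_0,\gamma)\in\mathcal Q_i$ and $\lambda\in k$. By \eqref{eq:line}, the pair
\[
Z=Z_0+xX_\lambda,\qquad g=\gamma\,u_\lambda(x)
\]
satisfies \eqref{eq:lang} over $k[x]$. It defines a line whose $k$-points form the coset $(Z_0,\gamma)\,\pi_i(U_\lambda)$. So the $k$-valued functions on $\mathcal Q_i$ that sum to zero over all these cosets form a space of dimension at least
\[
N/24=\#\mathcal Q_i/(24q^4).
\]
The equations have coefficients in $\bbF_p$, so the same bound holds for $\bbF_p$-valued functions. The system is a direct sum of copies of the corresponding system on $\pi_i(H)\cong H/H_i$, one for each left coset of $\pi_i(H)$. Together with Lemma~\ref{lem:chain}, this proves the theorem.
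\end{proof}

\subsection{A dual formulation}\label{subsec:dual}
We now enumerate the free factors as $U_j$ with $j\in\bbZ/q$. For an $H$-module $M$ let
\[
K(M)=\ker\Bigl(\bigoplus_jM^{U_j}\xrightarrow{\ \text{sum}\ }M\Bigr).
\]
For a field $\bbF$ and a normal subgroup $H'$ of finite index in $H$, put
\[
\nu_\bbF(H')=\frac{\dim_\bbF K(\bbF[H/H'])}{[H:H']}.
\]

Assume that $H'\subset F$ and let $M=\bbF[H/H']$. Each $U_j$ injects into $H/H'$, so the source and target of the sum map have the same dimension. Its kernel and cokernel therefore have the same dimension too. After applying $h\mapsto h^{-1}$, the dual of the cokernel is the space of functions that sum to zero over all left cosets of the $U_j$. Thus we have proved that
\begin{equation}\label{eq:nu}
\nu_{\bbF_p}(H_i)\ge\frac1{24q^4}\qquad\text{for all }i.
\end{equation}

The sum map is given by a matrix over $F$. Let $\iota_j\colon k\to U_j$ be the identification, and consider the $q\times q$ matrix
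\[
A=\bigl(\iota_0(x)^{-1}\iota_j(x)\bigr)_{x\in k,\ j\in\bbZ/q},
\]
whose entries lie in $F$. Left multiplication by $\sum_x\iota_j(x)$ identifies $\bbF[F/H']$ with $M^{U_j}$, and $M=\bigoplus_x\iota_0(x)\bbF[F/H']$. In these coordinates the sum map is $A$. Hence
\begin{equation}\label{eq:matrix}
\dim_\bbF\ker\bigl(A\text{ on }\bbF[F/H']^q\bigr)=q\,[F:H']\,\nu_\bbF(H').
\end{equation}

\section{Groups with positive homology gradient}\label{sec:groups}

Elements of $K(M)$ give cocycles on $H$ that are coboundaries on each $U_j*U_{j+1}$. We enlarge these subgroups so that their own first homology becomes negligible. The use of commuting generators for such a purpose goes back to Gaboriau \cite{Ga}; the factor $J\times\bbZ$ in the amalgam mentioned in the introduction plays a similar role.

\subsection{Necklace groups}
The \emph{graph product} of groups attached to the vertices of a simple graph is their free product modulo the relations that groups at adjacent vertices commute. The graph product over a full subgraph is a retract, hence a subgroup.

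\begin{defn}
Take vertices $o_j$ and finite graphs $L_j$ for $j\in\bbZ/q$. Join some vertices of $L_j$ to $o_j$ and some to $o_{j+1}$, but none to both. Attach $U_j$ to $o_j$, and attach a cyclic group $T_v$ to every other vertex $v$. The resulting graph product $\Gamma$ is a \emph{necklace group}. We denote by $B_j$ the subgroup spanned by $o_j$, $L_j$ and $o_{j+1}$.
\end{defn}

The vertices $o_j$ span the retract $H$. Each $B_j$ contains $U_j*U_{j+1}$ and so is infinite.

\begin{lemma}\label{lem:cocycles}
Let $(\Gamma_i)$ be a residual chain in a necklace group $\Gamma$, and let $\bbF$ be a field. Then
\[
-o(1)\le\frac{b_1(\Gamma_i;\bbF)}{[\Gamma:\Gamma_i]}-\nu_\bbF(H\cap\Gamma_i)\le\sum_j\frac{b_1(B_j\cap\Gamma_i;\bbF)}{[B_j:B_j\cap\Gamma_i]}.
\]
\end{lemma}

\begin{proof}
Let $M$ be a $\Gamma$-module. Consider a tuple $(m_j)_{j\in\bbZ/q}$ in $M$ with $m_j-m_{j-1}\in M^{U_j}$ for all $j$. The cocycles $\gamma\mapsto\gamma m_j-m_j$ on $B_j$ and $\gamma\mapsto\gamma m_{j-1}-m_{j-1}$ on $B_{j-1}$ agree on $U_j$. Every defining relation of $\Gamma$ lies within one $B_j$. So these cocycles combine to a cocycle on $\Gamma$.

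Every cocycle that is a coboundary on each $B_j$ arises in this way. It is a coboundary on $\Gamma$ if and only if there is $m\in M$ with $m_j-m\in M^{B_j}$ for all $j$. Taking successive differences identifies the tuples, modulo the constant ones, with $K(M)$. We obtain an exact sequence
\[
\bigoplus_jM^{B_j}\to K(M)\to H^1(\Gamma,M)\to\bigoplus_jH^1(B_j,M).
\]

Take $M=\bbF[\Gamma/\Gamma_i]$. As a module over a subgroup $B$, it is a direct sum of copies of $\bbF[B/(B\cap\Gamma_i)]$. Divide dimensions by $[\Gamma:\Gamma_i]$ and apply Shapiro's lemma. The first term contributes $\sum_j[B_j:B_j\cap\Gamma_i]^{-1}$, which tends to zero. The other terms contribute the three quantities in the statement.
\end{proof}

\subsection{Extending the chain}
We need a residual chain in $\Gamma$ that induces exactly our chain in $H$. For a vertex $v$ of $L=\bigsqcup_jL_j$, let $U(v)=U_j$ if $v$ is joined to $o_j$, and let $U(v)$ be trivial if $v$ is joined to no $o_j$.

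Define a graph $\tilde L$ with vertices $(v,hU(v))$, where $v\in L$ and $h\in H$. For each edge $vw$ of $L$ and each $h\in H$, join $(v,hU(v))$ to $(w,hU(w))$. The graph $\tilde L$ is locally finite, and $H$ acts on it with finite stabilizers. Let $\mathcal N$ be the graph product over $\tilde L$ with the group $T_v$ at $(v,hU(v))$.

The group $\mathcal N\rtimes H$ is generated by $H$ and the $T_v$. Its defining relations say that $T_v$ commutes with $U(v)$, and with $T_w$ for each edge $vw$. Hence
\begin{equation}\label{eq:semi}
\Gamma\cong\mathcal N\rtimes H.
\end{equation}

\begin{prop}\label{prop:necklace}
Every necklace group $\Gamma$ has a residual chain $(\Gamma_i)$ such that $(H\cap\Gamma_i)$ is a subsequence of $(H_i)$, each $\Gamma_i$ lies in $\mathcal N\rtimes F$, and
\[
\liminf_i\frac{b_1(\Gamma_i;\bbF_p)}{[\Gamma:\Gamma_i]}\ge\frac1{24q^4}.
\]
If all $T_v$ are infinite cyclic, it can be chosen to be a $p$-chain.
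\end{prop}

\begin{proof}
Let $\mathcal N_r$ be the graph product over the finite graph $H_r\backslash\tilde L$. There is a natural surjection
\[
\Gamma\to\Gamma^{(r)}=\mathcal N_r\rtimes H/H_r.
\]
Given a finite set of vertices of $\tilde L$, only finitely many elements of $H$ move one of them to within distance one of the set. So the full subgraph on this set maps isomorphically onto a full subgraph of $H_r\backslash\tilde L$ for large $r$. It follows that each non-trivial element of $\Gamma$ survives in $\Gamma^{(r)}$ for all large $r$.

Graph products of cyclic groups are residually finite, and those of infinite cyclic groups are residually $p$; see \cite{Gr}. The group $\mathcal N_r$ is finitely generated and normal of $p$-power index in $\Gamma^{(r)}$. So $\Gamma^{(r)}$ has the same residual properties.

Enumerate the non-trivial elements of $\Gamma$ as $\gamma_1,\gamma_2,\dots$. Choose $r_1<r_2<\cdots$ and, for each $i$, a finite quotient of $\Gamma^{(r_i)}$ in which $\gamma_i$ survives and through which $\Gamma^{(r_i)}\to H/H_{r_i}$ factors. Choose a $p$-group if all $T_v$ are infinite cyclic. Let $\Gamma_i$ be the intersection of the kernels of the maps from $\Gamma$ to the first $i$ of these quotients.

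Then $(\Gamma_i)$ is a residual chain with $H\cap\Gamma_i=H_{r_i}$ and $\Gamma_i\subset\mathcal N\rtimes H_{r_i}$. The inequality follows from Lemma~\ref{lem:cocycles} and \eqref{eq:nu}.
\end{proof}

We record two standard facts. First, by the universal coefficient theorem, a finitely generated group $\Lambda$ satisfies
\begin{equation}\label{eq:tors}
\log\#\tors H_1(\Lambda;\bbZ)\ge\bigl(b_1(\Lambda;\bbF_p)-b_1(\Lambda;\bbQ)\bigr)\log p.
\end{equation}
Second, let $\theta\colon G\to\bbZ$ be surjective, with kernel generated by $m$ elements. Then $\theta^{-1}(r\bbZ)$ is generated by $m+1$ elements. By Schreier's formula, every subgroup $\Lambda\subset\theta^{-1}(r\bbZ)$ of finite index satisfies
\begin{equation}\label{eq:schreier}
\frac{d(\Lambda)-1}{[G:\Lambda]}\le\frac mr.
\end{equation}

\subsection{The free-by-cyclic example}
Let each $L_j$ be a single edge, with one end joined to $o_j$ and the other to $o_{j+1}$. Let all $T_v$ be infinite cyclic. The necklace group is
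\[
\Gamma=\bigl\langle U_j,a_j,b_j\ (j\in\bbZ/q)\ \big|\ [U_j,a_j]=[a_j,b_j]=[b_j,U_{j+1}]=1\bigr\rangle.
\]
Let $G=\mathcal N\rtimes F$, a normal subgroup of index $q$.

\begin{lemma}\label{lem:fibre}
There is a surjection $\theta\colon G\to\bbZ$ whose kernel is finitely generated and free.
\end{lemma}

\begin{proof}
We first realize $G$ by a finite $2$-complex. Take $q$ polygons $P_x$, indexed by $x\in\bbZ/q$. The vertices of $P_x$, in cyclic order, are
\[
y_0,\ m_{0,x},\ y_1,\ m_{1,x},\ \dots,\ y_{q-1},\ m_{q-1,x}.
\]
Glue the polygons along the vertices $y_j$ to obtain a complex $X_0$. Let $Y_j$ be the star formed by the $q$ edges $[y_j,m_{j,x}]$, and let $Y_j'$ be the star formed by the $q$ edges $[m_{j,x},y_{j+1}]$. For each of these stars $Y$, attach $Y\times S^1$ along $Y\times\{1\}$. Finally, at each $m_{j,x}$ attach a square that fills the two circles through this vertex to a torus. Call the result $X$.

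The universal cover of $X_0$ is $H\times P$, where $P$ is one polygon, modulo $(h,y_j)\sim(hu,y_j)$ for $u\in U_j$. Indeed, this space retracts to the Bass--Serre tree of $H$, and $F$ acts freely on it with quotient $X_0$. Attach the lifts of the remaining cells to this contractible space. Each lifted star contributes a generator of the fundamental group, and each lifted torus contributes a commutator relation. They correspond to the vertices and edges of $\tilde L$, compatibly with the action of $F$. Hence $\pi_1X\cong\mathcal N\rtimes F=G$.

Next we define a circle-valued Morse function on $X$. In $P_x$, give $y_{x+r}$ the height $2r$ for $0\le r<q$, and give each $m_{j,x}$ the mean of the heights of its two neighbours. The heights are integers, and they increase strictly along both boundary paths from $y_x$ to $y_{x-1}$. So we may realize $P_x$ as a convex polygon on which the height is affine. Extend affinely over the squares, letting each circle rise by one. This gives a map $X\to\bbR/\bbZ$ that induces a surjection $\theta\colon G\to\bbZ$.

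The ascending link of a vertex is formed by the cells that attain their minimum there. There are two cases.
\begin{itemize}
\item At $y_j$, the ascending edges of $Y_j$ are each joined to the ascending direction of the circle of $Y_j$. The same holds for $Y_{j-1}'$. This gives two stars. Exactly one polygon, namely $P_j$, has its minimum at $y_j$, and its corner joins the two stars by one edge.
\item At $m_{j,x}$, exactly one of the two polygon edges ascends. It is joined to the ascending direction of its circle, which the torus joins to the ascending direction of the other circle. This is a path.
\end{itemize}
So all ascending links are trees. The descending links are trees for the same reason, since exactly one polygon, namely $P_{j+1}$, has its maximum at $y_j$.

By the Morse lemma of Bestvina and Brady \cite{BB}, the inclusion of a level set into the universal cover of $X$ is a homotopy equivalence. The level set is a graph, hence a tree. The kernel of $\theta$ acts on it freely and cocompactly.
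\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fbc}]
Let $(G_i)=(\Gamma_i)$ be the $p$-chain of Proposition~\ref{prop:necklace}. It lies in $G$, and
\[
\liminf_i\frac{b_1(G_i;\bbF_p)}{[G:G_i]}\ge\frac1{24q^3}.
\]
Let $G_i'$ be the intersection of $G_i$ with the $\Gamma$-conjugates of $\theta^{-1}(p^i\bbZ)$. These groups form a residual $p$-chain in $G$, and also in $\Gamma$. By Lemma~\ref{lem:fibre} and \eqref{eq:schreier}, their rank gradient is zero.

It follows from \eqref{eq:basic} that $b_1^{(2)}(G)=0$. By L\"uck's theorem, $b_1(G_i;\bbQ)/[G:G_i]\to0$. Now \eqref{eq:tors} gives the assertion about torsion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Take $F$ and $A$ as in \S\ref{subsec:dual}, and let $F_i=H_i$ and $F_i'=H\cap G_i'$. Both are residual $p$-chains in $F$. By \eqref{eq:nu} and \eqref{eq:matrix}, we have $\operatorname{null}(A,F_i)\ge1/(24q^3)$.

Since $b_1(G_i';\bbF_p)\le d(G_i')$, Lemma~\ref{lem:cocycles} shows that $\nu_{\bbF_p}(F_i')\to0$. By \eqref{eq:matrix}, this means that $\operatorname{null}(A,F_i')\to0$.
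\end{proof}

In characteristic zero the two chains cannot be distinguished. The normalized rational nullity of $A$ has the same limit along all residual chains in $F$, by \cite{Lu94}. Moreover, $\nu_\bbQ(F_i')\le\nu_{\bbF_p}(F_i')\to0$. Hence
\begin{equation}\label{eq:rational}
\nu_\bbQ(H_i)\to0.
\end{equation}

\subsection{The hyperbolic example}
Now let each $L_j$ be the $1$-skeleton of the icosahedron, with all $T_v$ of order two. Its graph product $W$ is the reflection group of the compact right-angled dodecahedron in hyperbolic $3$-space. Join one pair of antipodal vertices of $L_j$ to $o_j$, and another such pair to $o_{j+1}$. Let $\Gamma$ be the resulting necklace group.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
A graph product of finite groups is hyperbolic if its graph has no induced $4$-cycle \cite{Me}. The icosahedron has no such cycle. Its antipodal vertices are at distance three, so two neighbours of $o_j$ have no common neighbour other than $o_j$. Hence $\Gamma$ is hyperbolic.

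We have
\[
B_j=(U_j\times D)*_DW*_{D'}(D'\times U_{j+1}),
\]
where $D$ and $D'$ are infinite dihedral. The groups $W$, $U_j\times D$ and $D'\times U_{j+1}$ have vanishing first $\ell^2$-Betti number, and $D$ and $D'$ are infinite. The Mayer--Vietoris sequence gives $b_1^{(2)}(B_j)=0$; see \cite{Lu02} for these facts.

Let $(\Gamma_i)$ be the chain of Proposition~\ref{prop:necklace}. Apply Lemma~\ref{lem:cocycles} with $\bbF=\bbQ$. By \eqref{eq:rational} and L\"uck's theorem for the $B_j$, we obtain $b_1(\Gamma_i;\bbQ)/[\Gamma:\Gamma_i]\to0$. Thus $b_1^{(2)}(\Gamma)=0$.

A hyperbolic group has only finitely many conjugacy classes of torsion elements, so some member $G$ of the chain is torsion-free. Let $(G_i)$ consist of the later members. The first two assertions follow from Proposition~\ref{prop:necklace} and \eqref{eq:tors}.

The group $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex \cite{Da}. By Agol's theorems it is virtually special \cite{Ag13}, and hence virtually RFRS \cite{Ag08}. Kielak's theorem \cite{Ki} says that an infinite finitely generated virtually RFRS group with vanishing first $\ell^2$-Betti number virtually surjects onto $\bbZ$ with finitely generated kernel. Let $\theta$ be such a surjection, defined on a subgroup of finite index in $G$. Let $G_i'$ be the intersection of $G_i$ with the $G$-conjugates of $\theta^{-1}(i!\,\bbZ)$. By \eqref{eq:schreier}, this residual chain has rank gradient zero.
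\end{proof}

\subsection{Back to property T}\label{subsec:T}
Property~T does not rescue Conjecture~\ref{conj:luck}. The group $\mathrm{EL}_3(\bbF_p[F])$ has property~T by \cite{EJ}, and it contains $F$ by way of $x\mapsto\operatorname{diag}(x,x^{-1},1)$. The kernels of the reductions modulo $F_i$ and modulo $F_i'$ form two residual chains that meet $F$ in the two chains of Theorem~\ref{thm:free}. Normalized nullities do not change under induction from a subgroup. So the conjecture fails for this group as well.

The question of Bader and Sauer concerns the homology of the group itself, and it remains open. Necklace groups retract onto $H$ and so never have property~T. There is also an obstruction of another kind. By a theorem of Lackenaby \cite{La10}, a finitely presented group whose mod~$p$ homology grows linearly along its derived $p$-series is large. So for finitely presented groups with property~T the first $\bbF_p$-homology gradient vanishes along that series. Theorem~\ref{thm:fbc} shows that vanishing along one residual $p$-chain does not imply vanishing along the others. A positive answer must therefore use property~T for more than the vanishing of $b_1^{(2)}$ or the existence of a single action of cost one.

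\end{document}
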